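# Generic convex billiard tables are determined by their dynamics and by their spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a residual set of smooth strictly convex plane domains $\Omega$ has the following property. Any smooth strictly convex domain with the same Dirichlet spectrum, length spectrum or marked length spectrum as $\Omega$ is congruent to $\Omega$. Any such domain whose billiard map is topologically conjugate to that of $\Omega$, even only near the boundary, is similar to $\Omega$. The second domain need not be generic, analytic, symmetric or close to $\Omega$. For generic tables this answers Guillemin's conjugacy question, and Kac's question within the class of smooth strictly convex drums.

## 1. Introduction

A *table* is a bounded convex plane domain whose boundary is $C^\infty$ and has positive curvature. We identify it with its support function $h$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$. The radius of curvature is $\rho=h+h''$ and the perimeter is $\ell$. Tables form an open convex subset $\mathcal T$ of $C^\infty(\mathbb T)$, so residual subsets of $\mathcal T$ are dense.

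The billiard map $T$ acts on pairs $(\psi,\delta)\in\mathbb T\times(0,\pi)$. Here $\psi$ is the angle of the outer normal at the reflection point and $\delta$ is the angle with the tangent. An *$(n,q)$-orbit* closes up after $q$ reflections and $n$ turns. For coprime $n,q$, the *marked length spectrum* $\mathrm{ML}(n/q)$ is the largest length of an $(n,q)$-orbit. The *length spectrum* is the set of lengths of all periodic orbits, without marking or multiplicities. A tilde always refers to a second table.

Two billiard maps are *topologically conjugate near the boundary* if they are conjugate by a homeomorphism between neighbourhoods of the ends $\delta=0$ that matches these ends. A global conjugacy gives such a conjugacy, after replacing one table by its mirror image if the ends are exchanged.

**Theorem 1.** *There is a residual set $\mathcal G\subset\mathcal T$ such that the following holds for every $\Omega\in\mathcal G$ and every table $\tilde\Omega$.*

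* *(a) If the billiard maps are topologically conjugate near the boundary, then $\tilde\Omega$ is similar to $\Omega$.*
* *(b) If $\mathrm{ML}(n/q)=\widetilde{\mathrm{ML}}(n/q)$ for all sufficiently small $n/q$, then $\tilde\Omega$ is congruent to $\Omega$.*
* *(c) If the length spectra coincide, then $\tilde\Omega$ is congruent to $\Omega$.*
* *(d) If the Dirichlet spectra coincide, with multiplicities, then $\tilde\Omega$ is congruent to $\Omega$.*

**Corollary 2.** *Every $\Omega\in\mathcal G$ in a certain neighbourhood of the unit disc is determined by its Dirichlet spectrum among all bounded plane domains with smooth boundary.*

The theorem does not settle these questions for every table, and it names no explicit member of $\mathcal G$. Some exceptional set is necessary in (a), because any two ellipses are conjugate near the boundary [KK].

### Previous results

*Conjugacy.* Guillemin asked whether tables with topologically conjugate billiard maps are similar. Motivated by this, Glutsyuk [G] showed that open arcs have no such rigidity: any two strictly convex arcs of finite Lazutkin length have billiard maps that are smoothly conjugate near the boundary.

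For closed curves and global conjugacies, the answer is positive when one table is a disc [B] and when both are ellipses [KK]. The proof of the near-boundary Birkhoff conjecture in the preprints [OAI] extends this to the case where one table is an ellipse. Differentiable conjugacies are studied in [KS, KK, F]. To my knowledge, the question had not been answered for any non-integrable table.

*Spectra.* Kac's question [Ka] has a negative answer for polygons [GWW] and is open for smooth domains. The main positive results are these.

* Discs, Watanabe's special ovals [W] and ellipses of small eccentricity [HZ] are spectrally determined. Almost every ellipse is locally determined [Ko].
* Generic analytic domains with an axis of symmetry are determined within that class [Z].
* Symmetric tables near a disc or an ellipse are rigid under symmetric isospectral deformations [DKW, FKS].
* The marked length spectrum of a generic table determines the Lyapunov exponents of its maximizing periodic orbits [HKS1]. Tables sharing a marked length spectrum form a compact set up to congruence [V].

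An unpublished manuscript on the marked length spectrum of generic *analytic* tables is cited in [O]. I know of no earlier result that determines a set of smooth domains which is dense in some open set, among all tables, by any of these spectra.

### The method

A Baire argument shows that if a generic table has a partner with the same data, then so does a dense set of its small perturbations, with nearby partners. We perturb by a tiny oscillation of very high frequency $k$. The partner must then carry an oscillation of the same frequency.

The $(n,q)$-orbits with $q\approx k$ measure the modulus of one Fourier coefficient of this oscillation, in a coordinate that depends slightly on $n/q$. The partner could imitate the measurements for one value of $n$. Imitating them for three values forces its coordinate to depend on $n/q$ in the same way, and this dependence determines the table.

Several tools are borrowed. The formal series in §2 goes back to Lazutkin [L]. Loop functions and their use in the wave trace come from [MM, HZ]. The link between $(1,q)$-orbits and Fourier coefficients comes from [ADK, DKW], and several winding numbers were used near ellipses in [HKS2, Ko].

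## 2. Formal invariants of a table

The chords entering and leaving the state $(\psi,\delta)$ have normal angles $\psi\mp\delta$. Following [BM], put $S_h(\psi-\delta,\psi+\delta)=2h(\psi)\sin\delta$. Orbits are the sequences $(\varphi_j)$, with $0<\varphi_{j+1}-\varphi_j<2\pi$, whose consecutive triples are zeros of

$$E_h(\varphi_-,\varphi,\varphi_+)=\partial_2S_h(\varphi_-,\varphi)+\partial_1S_h(\varphi,\varphi_+)=\int_{(\varphi_--\varphi)/2}^{(\varphi_+-\varphi)/2}\rho(\varphi+s)\sin s\,ds.\tag{1}$$

An $(n,q)$-orbit satisfies $\varphi_{j+q}=\varphi_j+2\pi n$ and has length $\sum_{j=0}^{q-1}S_h(\varphi_j,\varphi_{j+1})$. The invariant area form is
$$\partial_1\partial_2S_h\,d\varphi_0\wedge d\varphi_1=\rho(\psi)\sin\delta\,d\psi\wedge d\delta .$$

We construct a formal series $\Phi(y,t)=\sum_{m\ge0}t^{2m}\Phi_m(y)$, with $\Phi-y$ periodic, such that
$$E_h[\Phi]:=E_h\big(\Phi(y-t,t),\Phi(y,t),\Phi(y+t,t)\big)=0 .$$
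For any series of this form, $\Phi_yE_h[\Phi]$ is odd in $t$, and
$$\Phi_yE_h[\Phi]=\tfrac{t^3}{12}\,\partial_y\big(\rho(\Phi)\Phi_y^3\big)+O(t^5).$$
Its mean in $y$ equals the mean of $\partial_y\big[S_h(\Phi(y,t),\Phi(y+t,t))\big]$, which is zero.

Define $\Phi_0$, the function $u=\Phi_0'>0$ and the constant $c>0$ by
$$\rho(\Phi_0)\,u^3=c,\qquad \Phi_0(0)=0,\qquad\Phi_0(2\pi)=2\pi .\tag{2}$$
Thus $X=\Phi_0^{-1}(\psi)$ is the Lazutkin coordinate.

For $m\ge1$ write $\Phi_m=u\zeta_m$. The coefficient of $t^{2m+3}$ in $\Phi_yE_h[\Phi]$ is $\frac c4\zeta_m''+\Pi_m$, where $\Pi_m$ involves only $\rho,\Phi_0,\dots,\Phi_{m-1}$. Since $\Pi_m$ has mean zero, exactly one periodic $\zeta_m$ of mean zero makes this coefficient vanish.

Define $\Psi$, even in $t$, and $\Delta$, odd in $t$, by $\Psi(x,t)\pm\Delta(x,t)=\Phi(x\pm t/2,t)$. Relate $x$ to $X$ by $\Psi(x,t)=\Phi_0(X)$. Define $\xi$ and $w$, both even in $t$, by
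$$x=X+t^2\xi(X,t),\qquad 2\sin\Delta\;\frac{\partial x}{\partial X}=t\,u(X)\big(1+t^2w(X,t)\big).\tag{3}$$
Write $\xi(X)=\xi(X,0)$ and $w(X)=w(X,0)$. Denote their Fourier coefficients by $b_j$ and $w_j$. Finally, let $J(x,t)\,dx\wedge dt$ be the pullback of the area form by $(\Psi,\Delta)$.

**Lemma 3.** *There is a constant $J_1$ such that $J=\frac c4t\,(1+J_1t^2+O(t^4))$, and*
$$w=\tfrac54\,\xi'-\tfrac1{32}\,u^2+\tfrac14J_1.\tag{4}$$

*Proof.* The series $J$ is odd in $t$. Invariance of the area form gives $J(x+t,t)=J(x,t)$, so by induction its coefficients are constant in $x$. In the variables $(X,t)$,
$$J\,\frac{\partial x}{\partial X}=c\,u^{-2}\sin\Delta\;\partial_t\Delta .$$
Write $\sin\Delta=\frac12tu\,(1+t^2d_1+\cdots)$. The right side is $\frac c4t\,\big(1+t^2(4d_1+u^2/8)+\cdots\big)$. Hence $J_1+\xi'=4d_1+u^2/8$. By (3), $w=d_1+\xi'$, and (4) follows. ∎

The quantities $c,u,\xi,w,J_1$ depend continuously on finitely many derivatives of $h$.

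**Lemma 4.** *For a residual set of tables,*
$$\operatorname{Im}\big(b_j\,\overline{b_{j+l}}^{\,2}\,b_{j+2l}\big)\neq0\qquad\text{for all }j\ge2,\ l\ge1.\tag{5}$$

*Proof.* Each condition is open. Its left side is real analytic along line segments in $\mathcal T$. Indeed, as functions of $\psi$, both $X$ and $\xi(X)$ are obtained from $\rho^{\pm1/3}$ by algebraic operations, differentiation and integration. So it suffices to find one table satisfying each condition.

Linearize at the unit circle, with $\rho=1+\epsilon e^{ij\psi}$, $\Phi=y+\epsilon\phi e^{ijy}$ and $d=t/2$, ignoring terms independent of $y$. Equation (1) gives
$$\phi=\frac{i\int_0^d\sin js\,\sin s\,ds}{\sin d\,\sin^2jd},\qquad \phi\cos jd=\frac i{3j}\Big(1+\frac{1-4j^2}{60}\,t^2+\cdots\Big).$$
Since $\Psi=x+\epsilon\phi\cos (jd)\,e^{ijx}$, to first order
$$b_j=\frac{i(4j^2-1)}{180j}\,\hat\rho(j).$$
The coefficients $\hat\rho(j)$ with $j\ge2$ can be chosen freely, so the required table exists. ∎

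## 3. Periodic orbits at scale $k$

### Conventions

A family of tables is *bounded in $C^r$* if $\|h\|_{C^r}$ and $\max 1/\rho$ are bounded on it. Fix such a family with $r\ge r_0$, where $r_0$ is a sufficiently large absolute constant. Fix also $K\ge1$ and an integer $M\ge10r$. Let $k$ be a large integer.

The letter $C$ denotes **absolute** constants, which may change from line to line and never depend on $r$. Implied constants, and the threshold for $k$, may depend on the family and on $r,K,M$. We write
$$O(\varepsilon)\ \text{ for }\ O(k^{C-2r/3}),\qquad O(\eta)\ \text{ for }\ O(k^{C-4r/3}).$$

Put $\Lambda=k^{2/3}$. Split $h=h_*+g$, with $\hat h_*(j)=\chi(j/\Lambda)\hat h(j)$. Here $\chi$ is a fixed smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then
$$\|h_*\|_{C^j}=O(\Lambda^{(j-r)_+})\ \text{ for all } j,\qquad\|g\|_{C^j}=O(\Lambda^{j-r})\ \text{ for }j\le r.$$
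Whenever a scale $k$ is in use, the objects of §2 are those of the table $h_*$, with $\Phi$ truncated after $m=M$.

**Lemma 5.** *For $|t|\le1/\Lambda$ and $|\alpha|\ge1$ we have $\partial^\alpha_{y,t}\Phi=O(\Lambda^{(|\alpha|+3-r)_+})$. In particular, $\Psi-x$, $\Delta$, $\xi$ and $w$ are bounded in $C^{r-C}$ there. For $|t|\le k^{-5/6}$ we have $E_h[\Phi]=O(\varepsilon)$ in $C^4$.*

*Proof.* Give $\rho_*^{(j)}(\Phi_0)$ weight $j$. Give $\Phi_m^{(j)}$ weight $2m+j-1$, for $(m,j)\ne(0,0)$. If $t$ has weight $-1$, then $\Phi-\Phi_0$ and the limits of integration in (1) have weight $-1$. Expanding (1) shows that $\Pi_m^{(j)}$ is a universal polynomial in these quantities, with monomials of weight at most $2m+1+j$.

Put $r'=r-2$. We claim that
$$\Phi_m^{(j)}=O\big(\Lambda^{(2m+\max(j,2)-1-r')_+}\big).$$
For $m=0$ this follows from (2). Assume it for indices below $m$, and consider a monomial of weight at most $W$, where $W\ge2m+1$. Each factor is $O(\Lambda^{(W-r')_+})$. Also, a factor of weight $\omega$ is $O(\Lambda^{(\omega+2-r')_+})$.

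If at most one of the latter exponents is positive, the monomial is $O(\Lambda^{(W-r')_+})$. If two or more are positive, their sum is at most $W+4-2r'\le W-r'$, and the same bound holds. This proves the claimed bound for $\zeta_m^{(j)}$ with $j\ge2$. Integration gives it for $j=0,1$. The same count applied to the derivatives of $u\zeta_m$ proves the claim.

Summing over $m\le M$ gives the first assertion. It follows that $\partial^\alpha E_{h_*}[\Phi]=O(\Lambda^{|\alpha|})$. This function vanishes to order at least $2M$ at $t=0$. By Taylor's formula it is $O(k^{C-M/3})$ in $C^4$ for $|t|\le k^{-5/6}$. Finally, $E_h=E_{h_*}+E_g$. ∎

### Resonance coefficients

Put $G(X)=u(X)\,g(\Phi_0(X))$. For an integer $\nu$ define
$$A(\nu,t)=\frac1{2\pi}\int_{\mathbb T}g(\Psi)\,\frac{2\sin\Delta}{t}\,e^{-i\nu x}dx=\frac1{2\pi}\int_{\mathbb T}G\,\sigma\,e^{-i\nu X}dX,$$
where, by (3),
$$\sigma=\big(1+t^2w(X,t)\big)\,e^{-i\nu t^2\xi(X,t)}.\tag{6}$$
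Note that $A(\nu,0)=\hat G(\nu)$. Write $A_q=A(q,2\pi/q)$.

**Lemma 6.** *Let $\nu\ge k/K$ and $|t|\le2\pi K/k$.*

1. *$A(\nu,t)=O(\nu^{C-r})$. In particular, it is $O(\eta)$ for $\nu\ge k^{4/3}$.*
2. *If $\nu\le k^{3/2}$, then $A(\nu,t)=\sum_{|m|\le k^{1/3}}\hat\sigma(m)\,\hat G(\nu-m)+O(\eta)$.*
3. *$|A(\nu,t)|\le3\max_{|q-\nu|\le\sqrt k}|A_q|+O(\eta)$.*

*Proof.* Part 1 holds because $g(\Psi)\sin\Delta/t$ is bounded in $C^{r-C}$.

For part 2, note that $\|\sigma-1\|_{C^{r-C}}=O(\nu t^2)=o(1)$. Consider the omitted terms of the convolution. When $|\nu-m|\ge\nu/2$, we have $\hat G(\nu-m)=O(k^{C-r})$, and the $|\hat\sigma(m)|$ sum to $O(k^{C-r/3})$. For the other terms $|m|\ge\nu/2$, so the $|\hat\sigma(m)|$ sum to $O(k^{C-r})$, while $\hat G=O(\varepsilon)$.

For part 3 we may assume $\nu\le k^{4/3}$. Part 2 with $t=2\pi/\nu$ gives
$$|\hat G(\nu)|\le|A_\nu|+O(1/k)\max_{|m|\le k^{1/3}}|\hat G(\nu-m)|+O(\eta).$$
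Iterating $2r$ times gives $|\hat G(\nu)|\le2\max|A_q|+O(\eta)$, with the maximum over $|q-\nu|\le2rk^{1/3}$. Now apply part 2 once more. ∎

Call $(n,q)$ *admissible* if $n,q$ are coprime, $q\le k^2$ and $0<n/q\le K/k$. With $t=2\pi n/q$, put
$$f_{n,q}(s)=\sum_{m\ne0}A(mq,t)\,e^{ims},\qquad R_{n,q}=\sum_{m\ge2}m^2|A(mq,t)|.$$

**Proposition 7.** *There is a polynomial $P$, of degree bounded independently of $h$ and $k$, with the following property. For each admissible $(n,q)$, the $(n,q)$-periodic states correspond to the critical points of a smooth function $L$ on $\mathbb T$, and their lengths are its critical values. With $t=2\pi n/q$,*
$$L(y)=qP(t)+qt\,f_{n,q}(qy+\pi n)+O(\eta)\quad\text{in }C^2.\tag{7}$$
*At a critical point $y$,*
$$2-\operatorname{tr}DT^q=\frac{4q}{ct}\big(1-J_1t^2+O(t^4)\big)L''(y).\tag{8}$$

*Proof.* In this proof $t_0=2\pi n/q$, and $t$ is a coordinate.

*Coordinates.* The map $(\Psi,\Delta)$ is $C^1$-close to $(\Phi_0(x),tu(x)/2)$. So, with $x=y+t/2$, the formula $(\varphi_0,\varphi_1)=(\Phi(y,t),\Phi(y+t,t))$ defines coordinates $(y,t)$ on a collar of $\delta=0$.

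By (1), $\partial E_h/\partial\varphi_+$ is comparable to $t$. Lemma 5 and the implicit function theorem give $T(y,t)=(y+t,t)+O(\varepsilon)$ in $C^3$ for $k^{-3}\le t\le k^{-5/6}$. In the variables $(y,k^2t)$ we have $DT=I+O(k^{-2})$. Hence, for $t$ comparable to $t_0$,
$$T^j(y,t)=(y+jt,t)+O(\varepsilon)\quad\text{in }C^3,\qquad 0\le j\le q.\tag{9}$$

*Loops.* By (1), consecutive angles $\delta$ of any orbit are comparable. On an $(n,q)$-orbit their mean is $t_0/2$, so one of them is comparable to $t_0$. Then (9) gives $t=t_0+O(\varepsilon)$ along the whole orbit.

Fix $y$. Consider the states $(y',t)$ with $\varphi_0=\Phi(y,t_0)$ and $|t-t_0|\le k^{-10}$. On these states,
$$\varphi_q-\varphi_0-2\pi n=\Phi(y'+q(t-t_0),t)-\Phi(y',t)+O(\varepsilon).$$
The main term vanishes at $t=t_0$, and its $t$-derivative is comparable to $q$. So there is exactly one zero. The resulting orbit segment satisfies
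$$\varphi_j(y)=\Phi(y+jt_0,t_0)+O(\varepsilon)\quad\text{in }C^2,$$
with no error for $j=0$ and $j=q$.

Put $L(y)=\sum_{j<q}S_h(\varphi_j,\varphi_{j+1})$. Then $L'=\Phi_y\,E_h(\varphi_{q-1}-2\pi n,\varphi_0,\varphi_1)$. This proves the statement about critical points.

*Lengths.* An orbit segment is critical for the action with fixed endpoints. So replacing $\varphi_j$ by $\Phi(y+jt_0,t_0)$ changes $L$ by a quadratic error, which is $O(\eta)$ in $C^2$. Writing $B_h=2h(\Psi)\sin\Delta$, we get
$$L(y)=q\sum_{m\in\mathbb Z}\hat B_h(mq,t_0)\,e^{imq(y+t_0/2)}+O(\eta).$$
Now $B_h=B_{h_*}+B_g$ and $\hat B_g(\nu,t)=tA(\nu,t)$. Since $\partial^\alpha B_{h_*}=O(\Lambda^{|\alpha|})$ and $q\ge k/K$, the terms of $B_{h_*}$ with $m\neq0$ are smaller than any power of $1/k$.

For $|t|\le2\pi K/k$, the same derivative bounds show that $\hat B_{h_*}(0,t)$ is within $O(\eta)$ of a Taylor polynomial of bounded degree. So is $tA(0,t)$, because $G=O(\varepsilon)$ and $w$ is bounded in $C^{r-C}$. This proves (7).

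*Traces.* Near these segments $T^q$ has a generating function $\mathcal W(\varphi_0,\varphi_q)$. At a periodic point,
$$2-\operatorname{tr}DT^q=\frac{\mathcal W_{11}+2\mathcal W_{12}+\mathcal W_{22}}{\mathcal W_{12}}=\frac{L''}{\Phi_y^2\,\mathcal W_{12}}.$$
The area form is $\mathcal W_{12}\,d\varphi_0\wedge d\varphi_q=(J+O(\varepsilon))\,dy\wedge dt$. By (9), $d\varphi_0\wedge d\varphi_q=(q\Phi_y^2+O(\varepsilon))\,dy\wedge dt$. Lemma 3 now gives (8). ∎

**Remark 8.** In the construction of loops we may fix the reflection point $\psi$ instead of $\varphi_0$. This gives a smooth connected family of $q$-chord loops, one based at each boundary point. Their endpoints are not conjugate, and the family contains all $(n,q)$-orbits.

## 4. What the four hypotheses say about resonances

For a matrix in $SL(2,\mathbb R)$, let $\operatorname{rot}\in\mathbb R/\mathbb Z$ be the rotation number of its action on rays. Then $2\cos(2\pi\operatorname{rot})$ is the trace, truncated to $[-2,2]$. Let $\Theta_{n,q}$ be the supremum of $2-2\cos(2\pi\operatorname{rot}DT^q)$ over all $(n,q)$-periodic states.

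**Lemma 9.** *If two billiard maps are topologically conjugate near the boundary, then $\Theta_{n,q}=\tilde\Theta_{n,q}$ for all sufficiently small $n/q$.*

*Proof.* There are invariant circles arbitrarily close to $\delta=0$ [L]. So orbits with small $n/q$ lie in the domain of the conjugacy. The conjugacy preserves their rotation numbers modulo $1$ and up to sign. Both rotation numbers lie in $(0,1/2)$, so they are equal.

It remains to see that $\pm\operatorname{rot}DF(0)$ is a topological invariant of an area-preserving germ $F$ fixing $0$. This is Naishul's theorem [N]. We recall a proof that includes the parabolic case.

Fix $\epsilon>0$. In a small punctured disc $D$, an orbit segment of $m$ steps makes $m\operatorname{rot}DF(0)$ turns around $0$, up to an error $\epsilon m+O(1)$, for suitable lifts. If the endpoints lie in a fixed compact set not containing $0$, a conjugacy changes this winding only by a sign and a bounded amount. So it suffices to find arbitrarily long segments in $D$ with such endpoints.

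If the points with a half-orbit contained in $D$ have positive area, Poincaré recurrence provides these segments. Otherwise there are points arbitrarily near $0$ that leave $D$ in both time directions, and we take their maximal segments in $D$. ∎

For each integer $p\ge 2$ we define four relations $h\sim\tilde h$ on $\mathcal T$.

* (a) $\Theta_{n,q}=\tilde\Theta_{n,q}$ for all coprime $n,q$ with $n/q<1/p$.
* (b) $\mathrm{ML}(n/q)=\widetilde{\mathrm{ML}}(n/q)$ for all $n/q<1/p$.
* (c) The length spectra coincide, and every periodic orbit of $h$ with length in $(\ell-1/p,\ell)$ is, up to reversal, a $(1,q)$-orbit for some $q$.
* (d) The Dirichlet spectra coincide.

In case (a) put $\mu=\tilde c/c$ and $\beta=\tilde J_1-J_1$. In the other cases put $\mu=1$ and $\beta=0$. For the first table put
$$D(Q)=\sup\{|A(\nu,t)|:\ \nu\ge Q,\ |t|\le2\pi K/k\}.$$

**Proposition 10.** *Fix one of these relations and a family bounded in $C^r$. For each pair $h\sim\tilde h$ in the family and each large $k$, there is a set $\mathcal B$ of at most $k^{1/50}$ integers, independent of $K$, with the following properties.*

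1. *If $q\ge Q\ge k/K$ and $q\notin\mathcal B$, then $\tilde A_q=O(k^CD(Q))+O(\eta)$. In cases (a), (b) and (c) this also holds for $q\in\mathcal B$.*
2. *Fix $n$. If $k$ is large, $q\in[k/2,2k]\setminus\mathcal B$ is prime to $n$, and $t=2\pi n/q$, then*
$$|\tilde A(q,t)|=\mu\big(1+\beta t^2+O(t^4)\big)|A(q,t)|+O(R_{n,q}+\tilde R_{n,q})+O(\eta).$$

The proof occupies §§4.1–4.3. In each case we define a number $\mathsf m_{n,q}\ge0$ such that
$$\big|\,\mathsf m_{n,q}-|A(q,t)|\,\big|\le2R_{n,q}+O(\eta),\tag{10}$$
and we show that, for $q\notin\mathcal B$,
$$\tilde{\mathsf m}_{n,q}=\mu\big(1+\beta t^2+O(t^4)\big)\,\mathsf m_{n,q}+O(\eta).\tag{11}$$
These two estimates give part 2.

For part 1 we may assume $q\le k^{4/3}$, by Lemma 6(1). That lemma and (10) also give
$$\mathsf m_{1,q}=O(k^CD(Q))+O(\eta).\tag{12}$$

### 4.1. Case (a)

Take $\mathcal B=\emptyset$. Let $\mathsf m_{n,q}$ be the maximum of $L''/(2q^3t)$ over the critical points of $L$. By (8),
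$$\Theta_{n,q}=\frac{8q^4}{c}\big(1-J_1t^2+O(t^4)\big)\,\mathsf m_{n,q}.$$
This gives (11) for all admissible pairs.

Write $f_{n,q}=f_1+f_2$, where $f_1=2\operatorname{Re}(Ae^{is})$ and $A=A(q,t)$. Then $|f_2|\le R_{n,q}/2$ and $|f_2''|\le2R_{n,q}$. So $f_{n,q}''\le2|A|+2R_{n,q}$ everywhere. At a global minimum of $L$ we have $f_1\le-2|A|+R_{n,q}+O(\eta)$, and hence $f_{n,q}''\ge2|A|-3R_{n,q}-O(\eta)$. This proves (10).

For part 1, combine (10)–(12) with Lemma 6. For $Q\le q\le k^{4/3}$ we get
$$|\tilde A_q|\le O(k^CD(Q))+O(\eta)+6\sum_{m\ge2}m^2\max_{|q'-mq|\le\sqrt k}|\tilde A_{q'}|.$$
Put $Y=\sup_{q\ge Q}q^{10}|\tilde A_q|$, which is finite. Since $6\sum_{m\ge2}m^2(0.99m)^{-10}<1/2$, we obtain
$$Y\le O(k^CD(Q))+O(\eta)+Y/2.$$
This proves part 1.

### 4.2. Case (b)

Take $\mathcal B=\emptyset$ and $\mathsf m_{n,q}=\frac12\max f_{n,q}$. Then (10) holds. By (7),
$$\mathrm{ML}(n/q)=qP(t)+2qt\,\mathsf m_{n,q}+O(\eta).$$
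First take a prime $q\in[k^{3/2},2k^{3/2}]$ and $1\le n\le\sqrt k$. By Lemma 6(1), both $\mathsf m_{n,q}$ and $\tilde{\mathsf m}_{n,q}$ are $O(\eta)$. So $P-\tilde P=O(\eta)$ at all the points $2\pi n/q$.

The degree of $P-\tilde P$ is bounded. Lagrange interpolation, at nodes with spacing comparable to $1/k$, gives $P-\tilde P=O(\eta)$ for all $|t|\le2\pi K/k$. Hence (11) holds for all admissible pairs.

The nonnegative function $\max\tilde f_{1,q}-\tilde f_{1,q}$ has mean $2\tilde{\mathsf m}_{1,q}$. Therefore $|\tilde A_q|\le2\tilde{\mathsf m}_{1,q}$, and part 1 follows from (11) and (12).

### 4.3. Cases (c) and (d)

We first locate the $(n,q)$-lengths inside the unmarked spectrum. In this subsection $c$ is the constant (2) of $h$ itself. Let $I_{n,q}$ be the closed interval of radius $q^{-7/2}$ centred at
$$\ell_{n,q}=n\ell-\frac{\pi^3c\,n^3}{3q^2}.$$
For bounded $n$ and large $q$ these intervals are disjoint, with gaps of order at least $q^{-3}$.

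**Lemma 11.** *Fix a family bounded in $C^r$ and $L_0>0$. For every sufficiently large $d$, each periodic orbit of length at most $L_0$ is of one of two kinds.*

* *It is transversal: it has at most $d$ reflections, and all its angles lie in $[1/d,\pi-1/d]$.*
* *Up to reversal, it is an $(n,q)$-orbit with $n=O(1)$ and length $\ell_{n,q}+O(q^{-4})$. Here $q$ exceeds a bound that tends to infinity with $d$.*

*The transversal lengths of each table can be covered by $O(\epsilon^{-2/(r-C)})$ intervals of length $\epsilon$.*

*Proof.* In Lazutkin's coordinates $(X,Y)$, with $Y$ comparable to $\delta$, the billiard map is $(X+Y+O(Y^3),\,Y+O(Y^4))$; see [L]. Suppose one angle of the orbit is small. Then $Y$ changes by $O(Y^3)$ over length $L_0$. So $n=O(1)$, and each step in $X$ equals $2\pi n/q+O(q^{-3})$.

Taylor expansion at the midpoint shows that an arc of $X$-length $s$ exceeds its chord by $cs^3/24+O(s^5)$. Summing gives the length formula. If no angle is near $0$ or $\pi$, the chords are bounded below and the orbit is transversal.

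For the covering, consider the following function of the initial state:
$$\sum_{j<q}S_h(\varphi_j,\varphi_{j+1})-p_0\,(\varphi_q-\varphi_0-2\pi n),\qquad p_j=-\partial_1S_h(\varphi_j,\varphi_{j+1}).$$
Its differential is $(p_q-p_0)\,d\varphi_q-(\varphi_q-\varphi_0-2\pi n)\,dp_0$. So transversal lengths are critical values of finitely many functions of two variables, bounded in $C^{r-C}$.

Yomdin's theorem [Y] states that the critical values of a $C^s$ function on a two-dimensional ball are covered by $O(\epsilon^{-2/s})$ intervals of length $\epsilon$, uniformly for bounded $C^s$ norm. This gives the last assertion. ∎

In case (c), let $\Sigma$ be the length spectrum. In case (d), let $\Sigma$ be the positive part of the singular support of $\sum_je^{-i\tau\lambda_j}$, where $\lambda_j^2$ are the Dirichlet eigenvalues. In both cases $\Sigma=\tilde\Sigma$. In both cases $\Sigma$ consists of lengths of periodic orbits and possibly multiples of $\ell$. In case (d) this is the Poisson relation [AM].

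**Lemma 12.** *Fix $n$, and let $q$ be large and prime to $n$. If $I_{n,q}$ contains no transversal length, then the largest and smallest $(n,q)$-lengths belong to $\Sigma$.*

*Proof.* Only case (d) needs proof. The argument adapts the one given for $n=1$ in [MM, §6] and [HZ]. Let $\phi_j$ be real orthonormal eigenfunctions. For boundary points $s,s'$ put
$$\mathcal K(\tau,s,s')=\sum_je^{-i\tau\lambda_j}\,\partial_{\mathbf n}\phi_j(s)\,\partial_{\mathbf n}\phi_j(s').$$
Place the origin inside $\Omega$, so that $\mathbf x\cdot\mathbf n>0$. Rellich's identity gives
$$2\sum_j\lambda_j^2e^{-i\tau\lambda_j}=\int_{\partial\Omega}(\mathbf x\cdot\mathbf n)\,\mathcal K(\tau,s,s)\,ds.\tag{13}$$

We use two standard facts about the wave kernel [AM, GM, PS].

* The wave front set of $\mathcal K$ is carried by billiard trajectories and boundary arcs of length $\tau$ from $s'$ to $s$.
* Near a transversally reflected trajectory with non-conjugate endpoints, $\mathcal K$ is microlocally $\int_0^\infty e^{-i\lambda(\tau-\mathcal D(s,s'))}a(s,s',\lambda)\,d\lambda$. Here $\mathcal D$ is the length of the trajectory and $a$ is a classical symbol of order $5/2$. Its leading coefficient is a positive function times a locally constant unimodular factor.

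After integration in $s$, only periodic trajectories contribute singularities to (13). For $\tau\in I_{n,q}$ these are the $(n,q)$-orbits and their reversals. The reversals contribute equally, because $\mathcal K$ is symmetric in $s,s'$.

All $(n,q)$-orbits lie in the connected family of Remark 8, on which the unimodular factor is constant. They are the critical points of $\mathcal D(s,s)$. So for $\tau$ on either side of the range of $\mathcal D(s,s)$, and up to a smooth function, (13) is a nonzero constant times
$$\int_{\partial\Omega}\Big(a_0(s)\,|\tau-\mathcal D(s,s)|^{-7/2}+O\big(|\tau-\mathcal D(s,s)|^{-5/2}\big)\Big)ds,\qquad a_0>0 .$$
This is unbounded as $\tau$ approaches either endpoint of the range from outside. ∎

*The two tables have the same intervals $I_{n,q}$.* In case (d), $\ell$ is a heat invariant. In case (c), apply Lemma 11 with $r$ arbitrarily large. It shows that $\ell$ is the least number in every neighbourhood of which $\Sigma$ has positive upper box dimension. So $\ell=\tilde\ell$ in both cases.

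By Lemma 11, for a set of $q$ of density one, $I_{1,q}$ contains no transversal length of either table. For such $q$, Lemma 12 shows that some $(1,q)$-length of $h$ is a $(1,q')$-length of $\tilde h$. Hence $q'=q\sqrt{\tilde c/c}+O(1/q)$. Taking consecutive such values of $q$ shows that $\sqrt{\tilde c/c}$ is an integer. By symmetry so is its inverse. Therefore $c=\tilde c$.

*The set $\mathcal B$.* Fix $n$. Call $q\in[\sqrt k,k^2]$ *exceptional for $n$* if $I_{n,q}$ contains a transversal length of either table. Lemma 11 with $\epsilon=k^{-7}$ shows that there are $O(k^{1/100})$ such $q$. Let $\mathcal B$ be the set of integers exceptional for some $n\le n(k)$. We choose $n(k)\to\infty$ so slowly that $|\mathcal B|\le k^{1/50}$.

Put $\mathsf m_{n,q}=\frac14(\max f_{n,q}-\min f_{n,q})$. Then (10) holds. For fixed $n$ and $q\notin\mathcal B$, the extreme $(n,q)$-lengths of each table are the extreme points of $\Sigma\cap I_{n,q}$. So (7) gives (11). Since $|\tilde A_q|\le4\tilde{\mathsf m}_{1,q}$, part 1 follows for $q\notin\mathcal B$.

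In case (c), the extra condition in the relation implies that $\Sigma\cap I_{1,q}$ consists of $(1,q)$-lengths of $h$ for every large $q$. Here we use that $(1,q')$-lengths with $q'$ bounded stay uniformly away from $\ell$. So $\tilde{\mathsf m}_{1,q}\le\mathsf m_{1,q}+O(\eta)$ also for $q\in\mathcal B$. This completes the proof of Proposition 10. ∎

### 4.4. Transfer of regularity

**Proposition 13.** *Fix one of the relations and $N\ge r_0$. Suppose $h\sim\tilde h$, where $h$ ranges over a family bounded in $C^N$ and $\tilde h$ over a family bounded in $C^{r_0}$. Then $\tilde h$ is bounded in $C^{N-C}$.*

*Proof.* Consider first cases (a), (b) and (c). Take $M=10N$, and suppose $\tilde h$ is bounded in $C^r$ with $r_0\le r\le N$. Choose $K$ with $4/K\le\min\tilde u$.

Lemma 6(1), applied to $h$ with exponent $N$, gives $D(k/K)=O(k^{C-N})$. Proposition 10(1) and Lemma 6(3) then give
$$\widehat{\tilde G}(\nu)=O(k^{C-N})+O(\eta)\qquad\text{for }|\nu|\ge2k/K.$$
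Since $\tilde h_*$ has no harmonic of order $k$,
$$\widehat{\tilde h}(k)=\sum_\nu\widehat{\tilde G}(\nu)\;\frac1{2\pi}\int_{\mathbb T}e^{i\nu X-ik\tilde\Phi_0(X)}dX.$$
For $|\nu|<2k/K$ the phase is non-stationary, so the integral is $O(k^{C-r})$, while $\widehat{\tilde G}(\nu)=O(\varepsilon)$. The terms with $|\nu|>k^{4/3}$ sum to $O(\eta)$. Thus
$$\widehat{\tilde h}(k)=O\big(k^{C-\min(N,4r/3)}\big)$$
for all large $k$. So $\tilde h$ is bounded in $C^{\min(N,4r/3)-C}$. Since $r_0$ is large, finitely many repetitions give the claim.

In case (d) we use Melrose's description of the heat invariants ([Me]; see [HZ, §2]). Let $\kappa$ be the curvature as a function of arc length. For each $m\ge1$, the quantity
$$\int(\kappa^{(m)})^2ds+\int Q_m(\kappa,\dots,\kappa^{(m-1)})\,ds\tag{14}$$
is a spectral invariant. Here $Q_m$ is a universal polynomial of weight $2m+2$, where $\kappa^{(j)}$ has weight $j+1$.

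For $m\ge3$, $Q_m$ is at most quadratic in $\kappa^{(m-1)}$. So the second integral is controlled by the $H^{m-1}$ norm of $\kappa$. By induction $\tilde\kappa$ is bounded in $H^{N-2}$, which gives the claim. ∎

## 5. Proof of the theorem

### 5.1. A Baire lemma

Call a pair $h^0\sim\tilde h^0$ *persistent* if, for every neighbourhood $\mathcal U$ of $\tilde h^0$, the set
$$Z_{\mathcal U}=\{h:\ h\sim\tilde h\text{ for some }\tilde h\in\mathcal U\}$$
is dense in some neighbourhood of $h^0$. The next lemma is a variant of Fort's theorem on generic continuity.

**Lemma 14.** *For any relation on $\mathcal T$, there is a residual set of $h^0$ for which every pair $h^0\sim\tilde h^0$ is persistent.*

*Proof.* Let $\mathcal U$ run over a countable base of $\mathcal T$. Remove from $\mathcal T$ the boundaries of the closed sets $\overline{Z_{\mathcal U}}$, which are nowhere dense. If $h^0$ remains and $h^0\sim\tilde h^0\in\mathcal U$, then $h^0$ lies in the interior of $\overline{Z_{\mathcal U}}$. ∎

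### 5.2. Probing a persistent pair

**Proposition 15.** *Let $h^0\sim\tilde h^0$ be persistent for one of the relations of §4. Let $l\ge1$, and let $z\in\mathbb C$ satisfy $|z|\in\{0,1\}$. Then there is $\tilde z$ with $|\tilde z|=|z|$ such that the invariants of $h^0$ and $\tilde h^0$ satisfy*
$$|\tilde b_j+\tilde z\,\tilde b_{j-l}|=|b_j+z\,b_{j-l}|\qquad(j\ne0,l).\tag{15}$$
*If $|z|=1$, then also*
$$\operatorname{Im}\big(\tilde z\,\tilde b_{-l}\big)=\operatorname{Im}\big(z\,b_{-l}\big),\tag{16}$$
$$\operatorname{Re}\big(\tilde z\,\tilde w_{-l}\big)+\tilde w_0=\operatorname{Re}\big(z\,w_{-l}\big)+w_0+\beta.\tag{17}$$

*Proof.* Let $\mathcal U$ be a small $C^{r_0}$-ball about $\tilde h^0$. Choose $N$ so large that $Z_{\mathcal U}$ is dense in a $C^{N-1}$-neighbourhood of $h^0$ in $\mathcal T$. We also take $N$ larger than an absolute constant. Put $a=k^{-N}$.

*Step 1: the perturbation.* Choose a set $V$ of $\lceil k^{1/10}\rceil$ integers in $[k,1.2k]$, at mutual distances at least $k^{3/4}$. We require each to be prime to $6$ and divisible by all primes in $[5,\log\log k]$. With $X$ and $u$ those of $h^0$, consider
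$$h^0+\frac a{u(X)}\sum_{v\in V}2\operatorname{Re}\big(e^{ivX}+z\,e^{i(v+l)X}\big).$$
This tends to $h^0$ in $C^{N-1}$ as $k\to\infty$. So for large $k$ there is a table $h$ within $k^{-k}$ of it in $C^k$ that has a partner $\tilde h\in\mathcal U$.

By Proposition 13, both $h$ and $\tilde h$ are bounded in $C^r$, with $r=N-C$. We apply §§3–4 to this pair at scale $k$. Since $N$ is large, every $O(\eta)$ term is $O(ak^{-10})$.

By non-stationary phase, $h_*=h^0+O(k^{-\infty})$ in every $C^j$. Hence
$$G=a\sum_{v\in V}2\operatorname{Re}\big(e^{ivX}+ze^{i(v+l)X}\big)+O(k^{-\infty}).$$
By Lemma 6, $D(k/K)=O(a)$ and $D(3k/2)=O(\eta)$ for each fixed $K$.

*Step 2: a good frequency.* Choose $v\in V$ with $|v-e/m|>5\sqrt k$ for all $e\in\mathcal B$ and $1\le m\le k^{1/100}$. This is possible because these conditions exclude at most $k^{3/100}$ elements of $V$.

Fix $n$. Let $q$ be prime to $n$ with $|q-v|\le3\sqrt k$, and put $t=2\pi n/q$. For $2\le m\le k^{1/100}$, Lemma 6(3) and Proposition 10(1) with $Q=3k/2$ give $\tilde A(mq,t)=O(\eta)$. By Lemma 6(1), larger $m$ contribute $O(k^{C-1.01r})=O(ak^{-10})$ to $\tilde R_{n,q}$. Also $R_{n,q}=O(\eta)$. So Proposition 10(2) gives
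$$|\tilde A(q,t)|=\mu\,(1+\beta t^2)\,|A(q,t)|+O(ak^{-4}).\tag{18}$$

Put
$$\gamma_j=\hat G(v+j)/a,\qquad\tilde\gamma_j=\widehat{\tilde G}(v+j)/(\mu a).$$
For $|j|\le2\sqrt k$, and up to $O(k^{-\infty})$, we have $\gamma_0=1$, $\gamma_l=z$ and $\gamma_j=0$ otherwise. By (18) with $n=1$ and Lemma 6(3), $\tilde\gamma_j=O(1)$ in this range. Lemma 6(2) then gives
$$|\tilde\gamma_j|=|\gamma_j|+O(1/k)\qquad\text{uniformly for }|j|\le\sqrt k.\tag{19}$$

*Step 3: three winding numbers.* Fix $j$ and $n$. Put $q=v+j$ and $\vartheta=qt^2=4\pi^2n^2/q$. By (6),
$$\sigma=1+\vartheta\big(-i\xi+w/q\big)-\tfrac12\vartheta^2\xi^2+O(k^{-3})\quad\text{in }C^2,$$
and likewise for $\tilde\sigma$. Define
$$\tilde\alpha_j=\sum_{|m-j|\le k^{1/3}}\tilde\gamma_m\Big(-i\,\tilde b_{j-m}+\frac{\tilde w_{j-m}}q\Big).$$
Define $\alpha_j$ in the same way for the first table, with $w_0$ replaced by $w_0+\beta$. By Lemma 6(2),
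$$\frac{|\tilde A(q,t)|^2}{(\mu a)^2}=|\tilde\gamma_j|^2+2\vartheta\operatorname{Re}\big(\overline{\tilde\gamma_j}\,\tilde\alpha_j\big)+\vartheta^2\big(|\tilde\alpha_j|^2+\tilde e_j\big)+O(k^{-3}),$$
where $\tilde e_j=O(|\tilde\gamma_j|)$ does not depend on $n$. The same formula without tildes gives $(1+\beta t^2)^2|A(q,t)|^2/a^2$.

There are three values of $n$, independent of $k$, that are prime to $q$ for large $k$. Take $1,2,3$ if $j=0$, and three primes larger than $|j|+3$ otherwise. By (18), the two quadratic polynomials in $\vartheta$ agree up to $O(k^{-3})$ at these three values. Comparing coefficients gives
$$|\tilde\gamma_j|^2=|\gamma_j|^2+O(k^{-3}),\tag{20}$$
$$\operatorname{Re}\big(\overline{\tilde\gamma_j}\,\tilde\alpha_j\big)=\operatorname{Re}\big(\overline{\gamma_j}\,\alpha_j\big)+O(k^{-2}),\tag{21}$$
$$|\tilde\alpha_j|^2=|\alpha_j|^2+O(k^{-1})\qquad(j\ne0,l).\tag{22}$$

*Step 4: the limit.* Multiplying all $\tilde\gamma_m$ by one unimodular number does not affect (19)–(22). So assume $\tilde\gamma_0>0$; then $\tilde\gamma_0\to1$. Pass to a subsequence along which $\tilde\gamma_l\to\tilde z$ and $\tilde h_*$ converges in $C^{r_0}$. The limit $\tilde h^\infty$ lies in the $C^{r_0}$-closure of $\mathcal U$, and $|\tilde z|=|z|$.

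By (19), $\tilde\alpha_j\to-i(\tilde b_j+\tilde z\,\tilde b_{j-l})$. So (22) gives (15) for the pair $h^0,\tilde h^\infty$. Since $b_0$ and $\tilde b_0$ are real, (21) with $j=0$ gives (16).

Now let $|z|=1$. Add the equations (21) for $j=0$ and $j=l$, and multiply by $v$. Three kinds of terms appear on the left.

* The terms containing $\tilde b_{j-m}$ with $m\in\{0,l\}$ cancel exactly. Their sum is the real part of $-i$ times a Hermitian form.
* The terms with $m\notin\{0,l\}$ tend to zero by dominated convergence. Indeed, $v\tilde\gamma_m$ is uniformly bounded by (19) and tends to zero for each $m$ by (20). The coefficients $\tilde b_m$ and $\tilde w_m$ are uniformly $O((1+|m|)^{-2})$.
* The remaining terms tend to $2\tilde w_0+2\operatorname{Re}(\tilde z\,\tilde w_{-l})$.

In the same way, the right side tends to $2(w_0+\beta)+2\operatorname{Re}(z\,w_{-l})$. This proves (17) for $h^0,\tilde h^\infty$.

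Finally, shrink $\mathcal U$ to $\tilde h^0$ and take a convergent subsequence of the numbers $\tilde z$. All quantities in (15)–(17) are continuous in $C^{r_0}$, so the identities hold for $h^0,\tilde h^0$. ∎

### 5.3. Recovering the table

**Proposition 16.** *If $h^0\sim\tilde h^0$ is persistent for one of the relations of §4 and $h^0$ satisfies (5), then the two tables are similar.*

*Proof.* Equation (15) with $z=0$ and $l=1$ gives $|\tilde b_j|=|b_j|$ for $j\ge2$. These numbers are nonzero by (5). Put $c_{j,l}=b_j\overline{b_{j+l}}$. For $|z|=1$, equation (15) with index $j+l$ becomes
$$\operatorname{Re}(\tilde z\,\tilde c_{j,l})=\operatorname{Re}(z\,c_{j,l})\qquad(j\ge2).\tag{23}$$

Take $l=1$ and $z=\overline{c_{m,1}}/|c_{m,1}|$. The equation for $j=m$ forces $\tilde z=\overline{\tilde c_{m,1}}/|c_{m,1}|$. So the plane vectors $(c_{j,1})_{j\ge2}$ and $(\tilde c_{j,1})_{j\ge2}$ have the same scalar products. They therefore differ by a single rotation or reflection of $\mathbb C$.

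Replace the functions $(\tilde u,\tilde\xi,\tilde w)(X)$ by $(\tilde u,\pm\tilde\xi,\tilde w)(\pm X+X_0)$. This preserves (4), and it preserves (15)–(17) after a corresponding change of $\tilde z$. A translation rotates all $\tilde c_{j,1}$ by the same angle, and the change of sign conjugates them. So we may assume $\tilde c_{j,1}=c_{j,1}$ for all $j\ge2$.

Then $\tilde b_j/b_j$ is a unimodular constant for $j\ge2$. Hence $\tilde c_{j,l}=c_{j,l}$ for every $l$. By (5), $c_{2,l}$ and $c_{2+l,l}$ are linearly independent over $\mathbb R$. So (23) forces $\tilde z=z$, for every $l$ and every unimodular $z$.

Now (16) gives $\tilde b_{-l}=b_{-l}$ for all $l\ge1$. Subtracting the equations (17) for $z$ and $-z$ gives $\tilde w_{-l}=w_{-l}$ for all $l\ge1$. Thus $\tilde\xi-\xi$ and $\tilde w-w$ are constant. By (4), $\tilde u^2-u^2$ is constant. Both $u$ and $\tilde u$ are positive with mean $1$, so $\tilde u=u$.

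Undoing the substitution and using (2), we obtain
$$\tilde\rho(\psi)=\frac{\tilde c}{c}\,\rho(\pm\psi+\psi_0).$$
So the tables are similar. ∎

### 5.4. Proof of Theorem 1

Let $\mathcal G$ be the intersection of the following residual sets:

* the set given by Lemma 4;
* the sets given by Lemma 14 for the countably many relations of §4;
* the set of tables with finitely many periodic orbits of each period, which is residual by [PS, XZ].

Let $\Omega\in\mathcal G$. Each hypothesis of the theorem implies the corresponding relation of §4 for some $p$. For (b) and (d) this is immediate, and for (a) it is Lemma 9. For (c), $\Omega$ has only finitely many transversal lengths below $\ell$, so Lemma 11 gives the extra condition.

The pair is therefore persistent, and Proposition 16 shows that the tables are similar. In cases (c) and (d) the perimeters agree by §4.3. In case (b) they agree because $\ell=\lim_q\mathrm{ML}(1/q)$. So in these three cases the tables are congruent. ∎

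### 5.5. Proof of Corollary 2

It suffices to show that a smooth domain isospectral to a table near the unit disc is itself a table. We argue as in [HZ, §2]. Let tables $\Omega_i$ tend to the unit disc, and let $\tilde\Omega_i$ be isospectral smooth domains.

The heat invariants include the Euler characteristic, $\ell$ and $\int\kappa^2ds$. So $\tilde\Omega_i$ is simply connected and $\|\tilde\kappa_i-1\|_{L^2}\to0$. The invariant (14) with $m=1$ has the form $\int(\kappa')^2+\text{const}\int\kappa^4$. Since $\int\kappa^4=O(\|\kappa\|_{L^2}^3\|\kappa\|_{H^1})$, it bounds $\tilde\kappa_i$ in $H^1$. Hence $\tilde\kappa_i\to1$ uniformly, and $\tilde\Omega_i$ is a table for large $i$. ∎
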